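\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Of}{\Omega_{\mathrm f}}
\newcommand{\Oe}{\Omega_{\mathrm e}}
\newcommand{\Gc}{\Gamma_{\mathrm c}}
\newcommand{\Gf}{\Gamma_{\mathrm f}}
\newcommand{\FF}{\mathcal F}
\newcommand{\nn}{\mathbf n}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up for the fluid-structure interaction problem]
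{Finite-time blow-up for the fluid-structure interaction problem with a free interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the incompressible Navier-Stokes equations coupled, across a moving
interface, to the Lam\'e system or the wave equation. We prove that smooth solutions
can blow up in finite time, in two and in three dimensions, without external force
and for all values of the physical constants. For every analytic body diffeomorphic
to a ball, with fluid filling the rest of $\RR^3$, there is a smooth compactly
supported initial velocity of the body for which the interface forms a cusp at a
time $T$, and $\|\nabla u\|_{L^\infty}$ is comparable to $(T-t)^{-1}$. The fluid is
initially at rest and the body is undeformed. The same happens for two-dimensional
flows in a channel with no-slip walls and two elastic layers. In the channel we also
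give prestrained data for which the solid does not interpenetrate before the blow-up.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper shows that the free interface problem for a viscous incompressible fluid
and an elastic body has smooth solutions which become singular in finite time. In
this model the fluid obeys the Navier-Stokes equations in a moving domain, and the
displacement of the body solves the Lam\'e system, or the wave equation, in the
reference domain. Velocities and normal stresses agree on the interface, whose
position is one of the unknowns.

The local theory begins with Coutand and Shkoller \cite{CS1,CS2}. The regularity
required of the data was lowered in \cite{KT,RV,BGT}, and Kukavica, Li, and Tuffaha
\cite{KLT} proved local existence and uniqueness in a flat channel for fluid
velocities in $H^{3/2+\epsilon}$ and structure velocities in $H^{1+\epsilon}$.
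Small solutions are global in various damped models \cite{IKLT,KO,IKO}, and Coutand
\cite{C} removed the damping near a flat equilibrium. These results leave open
whether a large solution can lose its regularity. To our knowledge, no example was
known in any dimension.

For related two-dimensional models there is no such loss. Strong solutions with a
rigid body persist up to a collision \cite{T}, and collisions are excluded for
suitable smooth shapes \cite{Hi}. For a fluid below an elastic beam, strong solutions
are global for all data. This was proved by Grandmont and Hillairet \cite{GH} with
structural damping and recently by Liu \cite{L} without it. The known finite-time
collisions in incompressible viscous models rely on rough boundaries or on slip; see
\cite{GVH,TW}. A viscous free surface can touch itself \cite{CCFGG,CS3}, but the
velocity then stays smooth. Finally, the three-dimensional Navier-Stokes equations
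are now known to blow up under a smooth force (see \cite{LR}), a phenomenon that is
absent in two dimensions.

We prove that global regularity fails for a bulk elastic body, already in two
dimensions and without a force. An elastic wave travels from the interior of the body
to the interface and folds it into a cusp. The velocity, the pressure, and the
enstrophy of the fluid stay bounded, and the displacement is $C^\infty$ up to and
including the singular time $T$. The velocity gradient grows like $(T-t)^{-1}$.

The difficulty is that two boundary conditions have to hold on a surface which is
degenerating, in a regime where the estimates of the local theory are not available.
We construct the fluid motion first and the solid afterwards. The argument has three
steps.

First, we take the fluid motion to be irrotational. Such a flow solves the
Navier-Stokes equations after any change of the time variable, and the force which it
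exerts on the body can be expressed through tangential and time derivatives of
Lagrangian traces. Second, we find an irrotational flow with a square-root branch
point that reaches the interface at time $T$, in such a way that these traces remain
real-analytic through the time $T$. This is the main point. It requires the branch
point to coincide, at every time, with a critical value of the complexified
Lagrangian parametrization of the interface. We show that this requirement turns the
motion into an ordinary differential equation in a Banach space of holomorphic
functions. Third, we solve the elastic equation with the resulting displacement and
traction as Cauchy data, using the distance to the interface as the evolution
variable. The solution exists in a collar whose width does not depend on the speed of
the fluid motion. If the motion is fast enough, finite speed of propagation gives a
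solution in the whole body.

Several of the ingredients have a history. Cusps produced by a critical point of a
conformal map are classical in Hele-Shaw and Stokes flows \cite{HR,EF}. The use of
potential flows to carry one analytic surface onto another follows the work of Glass
and Horsin \cite{GHo} on Lagrangian controllability. Exchanging the time and a space
variable is a standard device in the boundary control of one-dimensional waves
\cite{Li}, and we combine it with Ovsyannikov's proof of the Cauchy-Kovalevskaya
theorem \cite{O}.

The three steps occupy Sections~\ref{sec3}--\ref{sec5}. The theorems, stated in
Section~\ref{sec2}, are proved in Section~\ref{sec6}.

\section{The setting and the main results}\label{sec2}

The container $\Omega$ is $\RR^3$, a bounded smooth domain in $\RR^3$, or the channel
$\TT^2\times(0,L)$, where $\TT=\RR/2\pi\ZZ$. The reference solid $\Oe$ is a bounded
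open set with closure in $\Omega$ and with real-analytic boundary $\Gc$. We write
$\Of=\Omega\setminus\overline{\Oe}$ and $\Gf=\partial\Omega$, and $N$ is the unit
normal on $\Gc$ pointing out of $\Oe$.

The particle with label $y$ is located at $\eta(t,y)$. In $\Oe$ we have $\eta=y+w$.
In $\Of$ we have $\eta_t=v=u\circ\eta$, and we set $q=p\circ\eta$. The equations are
\begin{align}
 &u_t+u\cdot\nabla u-\nu\Delta u+\nabla p=f,\qquad \dv u=0
   &&\text{in }\Of(t)=\eta(t,\Of),\label{NS}\\
 &\mathcal Lw:=\rho w_{tt}-\dv\Sigma(w)=0&&\text{in }\Oe,\label{EL}\\
 &v=w_t,\qquad \Sigma(w)N=(\sigma\circ\eta)\cof(\nabla\eta)N&&\text{on }\Gc,\label{BC}\\
 &v=0&&\text{on }\Gf.\label{wall}
\end{align}
If $\Omega=\RR^3$, then $u$ and $p$ tend to zero at infinity. The stresses are
\[
 \sigma=\nu\nabla u+\nu'(\nabla u)^T-pI,\qquad
 \Sigma(w)=\mu\nabla w+\mu'(\nabla w)^T+\lambda(\dv w)I .
\]
The constants $\nu,\rho,\mu>0$ are arbitrary, and $\nu'\in\{0,\nu\}$. For the solid,
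either $\mu'=\lambda=0$ (the wave equation) or $\mu'=\mu$ and $\lambda\ge0$ (the
Lam\'e system). The equations of \cite{KLT} correspond to $\nu=\rho=\mu=1$ and
$\nu'=\mu'=\lambda=0$. The initial conditions are
\[
 (\eta,v)|_{t=0}=(\eta_0,v_0)\quad\text{in }\Of,\qquad
 (w,w_t)|_{t=0}=(w_0,w_1)\quad\text{in }\Oe,
\]
where $\eta_0$ is a smooth orientation-preserving diffeomorphism onto its image, equal
to $\id+w_0$ on $\Gc$. We say that the solution \emph{starts from rest} if
$\eta_0=\id$, $v_0=0$, $w_0=0$, and $w_1\in C_c^\infty(\Oe)$. Such data satisfy the
compatibility conditions of all orders.

Let $a=\cof\nabla\eta$ and $J_0=\det\nabla\eta_0$, and let
$\mathbb D_\eta v=\nu G+\nu'G^T$ with $G=\nabla v(\nabla\eta)^{-1}$. The Lagrangian
form of \eqref{NS} is
\begin{equation}\label{Lag}
 J_0v_t-\dv\bigl((\mathbb D_\eta v-qI)a\bigr)=J_0f\circ\eta,\qquad a:\nabla v=0
 \qquad\text{in }\Of .
\end{equation}
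A \emph{strong solution} on $[0,T']$ is a solution of \eqref{EL}--\eqref{Lag} such
that, for some $\epsilon>0$,
\[
 v\in L^2_tH_y^{5/2+\epsilon}\cap H^1_tL^2_y,\qquad q\in L^2_tL^6_y,\qquad
 \nabla q\in L^2_tL^2_y,\qquad w\in C_tH^2_y\cap C^1_tH^1_y .
\]
This class contains the solutions constructed in \cite{KLT}.

\begin{Definition}\label{D01}
A solution on $[0,T)$ \emph{forms a cusp at time $T$} if the following hold.
\begin{enumerate}
\item[(a)] For every $T'<T$ it is a strong solution on $[0,T']$, smooth up to the
boundary in each phase, and $\eta(t,\cdot)$ embeds $\overline{\Of}$ for $t<T$.
Moreover, $w\in C^\infty([0,T]\times\overline{\Oe})$.
\item[(b)] The norms $\|u\|_{L^\infty}$, $\|u\|_{H^1}$, and $\|p\|_{L^\infty}$, taken
over $\Of(t)$, are bounded on $[0,T)$.
\item[(c)] For $t$ close to $T$,
\[
 \frac{C^{-1}}{T-t}\le\|\nabla u(t)\|_{L^\infty(\Of(t))}\le\frac{C}{T-t}.
\]
\item[(d)] The map $\eta(T,\cdot)$ is injective on $\Gc$ and is an immersion outside
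finitely many closed curves. Across each of these curves, the profile of the
interface is similar to $s\mapsto(cs^3,-s^2/2)+O(s^4)$, with $c>0$.
\end{enumerate}
\end{Definition}

Our main result concerns a body immersed in a fluid which fills the space.

\begin{Theorem}\label{T01}
Let $\Omega=\RR^3$ and $f=0$, and assume that the real-analytic surface $\Gc$ is
diffeomorphic to a sphere. There exists $T_0>0$ such that for every $T\in(0,T_0]$
there is a solution of \eqref{NS}--\eqref{BC} which starts from rest and forms a cusp
at time~$T$.
\end{Theorem}

The next theorem treats containers with no-slip walls. We call a solution
\emph{two-dimensional} if $u$, $p$, and $w$ do not depend on the second coordinate
and $u_2=w_2=0$.

\begin{Theorem}\label{T02}
In each of the following cases, there exist $T>0$ and a solution of
\eqref{NS}--\eqref{wall} which starts from rest and forms a cusp at time $T$.
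\begin{enumerate}
\item[(i)] $\Omega=\TT^2\times(0,L)$, $\Oe=\TT^2\times((L_1,L_2)\cup(L_3,L_4))$ with
any $0<L_1<L_2<L_3<L_4<L$, and $f=0$. The solution is two-dimensional.
\item[(ii)] $\Omega$ is a bounded smooth domain containing $\{|y|\le2\}$,
$\Oe=\{|y|<1/n\}\cup\{1<|y|<2\}$ with $n$ sufficiently large, and $f=0$.
\item[(iii)] $\Omega=\TT^2\times(0,L)$ and $\Oe=\TT^2\times(L_1,L_2)$ with any
$0<L_1<L_2<L$. Given $k\in\mathbb N$ and $\varepsilon>0$, the force is a suitable
$f\in C^\infty([0,T]\times\overline\Omega)$, supported in
$\{L-\varepsilon\le x_3<L\}$, with $\|f\|_{C^k}\le\varepsilon$. The solution is
two-dimensional.
\end{enumerate}
\end{Theorem}

Linear elasticity does not prevent interpenetration of the solid, and
Theorems~\ref{T01} and~\ref{T02} make no claim about the injectivity of $\eta$ in
$\Oe$. The following result shows that the blow-up need not be preceded by
interpenetration.

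\begin{Theorem}\label{T03}
In the setting of Theorem~\ref{T02}\,(i), there are smooth data
$(\eta_0,v_0,w_0,w_1)$ and a two-dimensional solution which forms a cusp at a time
$T>0$ and has the following property. For every $t\in[0,T)$, the map $\eta(t,\cdot)$
is an orientation-preserving diffeomorphism from $\overline{\Oe}$ onto
$\Omega\setminus\Of(t)$. At $t=T$, the Jacobian of $\id+w$ vanishes only on the curves
in Definition~\ref{D01}\,(d).
\end{Theorem}

The singularity cannot be avoided by choosing another strong solution.

\begin{Proposition}\label{P01}
For the data and forces of Theorems~\ref{T01}--\ref{T03}, the strong solution is
unique on $[0,T']$ for every $T'<T$, and there is no strong solution on $[0,T]$.
\end{Proposition}

\begin{Remark}
In all the unforced results, the component of the fluid in which the singularity
forms does not touch a rigid wall. The reason is that an irrotational incompressible
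flow which vanishes on a wall vanishes identically. Theorem~\ref{T02}\,(iii) has
exactly the geometry of \cite{KLT}, and there we need the small force near the wall.
We do not know whether it can be removed. We also do not prove that the blow-up is
stable under perturbations of the data. The strains involved are not small, and the
results say nothing about nonlinear materials whose stored energy diverges under
total compression.
\end{Remark}

\section{Potential motions}\label{sec3}

We work in two model geometries.
\begin{enumerate}
\item[(E)] $S\subset\RR^3$ is a real-analytic surface diffeomorphic to a sphere, and
the fluid lies outside.
\item[(P)] $S=\TT^2\times\{0\}\subset\TT^2\times\RR$, the fluid lies above, and all
motions are two-dimensional.
\end{enumerate}
A function is called analytic on a compact set if it is real-analytic in a
neighborhood of that set.

\begin{Definition}\label{D02}
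A \emph{potential motion} on a compact interval $I$, with interior and left endpoint
forming the set $I'$, is a pair $(X,\Phi)$ with the following properties.
\begin{enumerate}
\item[(a)] The map $X$ is analytic on $I\times S$. For $\theta\in I'$, the map
$X(\theta,\cdot)$ is an embedding, whose image is a graph in case (P). We denote by
$\FF_\theta$ the region outside, or above, this image.
\item[(b)] For $\theta\in I'$, the function $\Phi(\theta,\cdot)$ is harmonic in
$\FF_\theta$ and tends to zero at infinity. It is smooth in $(\theta,x)$ up to the
boundary, and $X_\theta=\nabla\Phi\circ X$.
\item[(c)] The trace $\Phi\circ X$ is analytic on $I\times S$. Also, $\Phi$ is
analytic in $(\theta,x)$ for $\theta\in I$ and $x$ outside a bounded set.
\end{enumerate}
\end{Definition}

The Poisson formula outside a large ball, or above a high plane, gives
\begin{equation}\label{decay}
 |\partial_\theta^j\nabla^k\Phi|\le C_{jk}|x|^{-1-k}\ \text{ in case (E)},\qquad
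 |\partial_\theta^j\nabla^k\Phi|\le C_{jk}e^{-x_3}\ \text{ in case (P)}
\end{equation}
outside a bounded set, uniformly in $\theta\in I$.

\begin{Lemma}\label{L01}
Let $(X,\Phi)$ be a potential motion, let $\vartheta(t)$ be a smooth function with
values in $I'$, and let $p_0\in\RR$. Set
\[
 \phi(t,x)=\vartheta'(t)\Phi(\vartheta(t),x),\qquad u=\nabla\phi,\qquad
 p=p_0-\phi_t-\tfrac12|u|^2 .
\]
Then $(u,p)$ solves \eqref{NS} with $f=0$ in $\FF_{\vartheta(t)}$, and the boundary
moves with the fluid along $\eta=X(\vartheta(t),\cdot)$. On the boundary, and on any
other material surface, the vector $\nn=\cof(\nabla\eta)N$ satisfies
\begin{equation}\label{traction}
 (\sigma\circ\eta)\nn=-(\nu+\nu')\nn_t
 +\Bigl(\partial_t(\phi\circ\eta)-\tfrac12|\eta_t|^2-p_0\Bigr)\nn .
\end{equation}
\end{Lemma}

\begin{proof}
We have $\Delta u=0$, $\dv u=0$, and $u_t+u\cdot\nabla u=\nabla(\phi_t+|u|^2/2)$,
which gives \eqref{NS}. Since $\nabla\eta_t=(\nabla u\circ\eta)\nabla\eta$ and
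$\dv u=0$, we have $\nn_t=-(\nabla u\circ\eta)^T\nn$. The matrix $\nabla u$ is
symmetric, so the viscous part of the traction equals $-(\nu+\nu')\nn_t$. The pressure
part follows from $\partial_t(\phi\circ\eta)=(\phi_t+|u|^2)\circ\eta$.
\end{proof}

For an oriented orthonormal tangent frame $(e,e')$ we have
$\nn=\partial_e\eta\times\partial_{e'}\eta$. Thus the right side of \eqref{traction}
is a polynomial in tangential and time derivatives of the traces of $\eta$ and
$\phi\circ\eta$. It remains analytic on $S$ even if $X$ ceases to be an immersion.

\begin{Lemma}\label{L02}
In case (E), let $S_*$ be a real-analytic surface diffeomorphic to a sphere. In case
(P), let $S_*$ be the graph of an analytic function $H(x_1)$ with mean zero. Then
there is a potential motion on $[0,1]$ with $X(0,\cdot)=\id$ and $X(1,S)=S_*$, for
which Definition~\ref{D02}\,(a)--(b) hold also at $\theta=1$.
\end{Lemma}

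\begin{proof}
We first choose embeddings $\iota_\theta$ of $S$, analytic on $[0,1]\times S$, with
$\iota_0=\id$ and $\iota_1(S)=S_*$. In case (P), take
$\iota_\theta(y)=y+\theta H(y_1)e_3$. In case (E), both surfaces bound smooth balls by
Alexander's theorem \cite[Theorem~1.1]{Ha}, and are therefore smoothly isotopic by the
disc theorem \cite[Chapter~8]{Hir}. Approximate the isotopy in $C^1$ by a polynomial
$R_\theta(y)$. With $\pi_*$ the nearest-point projection onto $S_*$, put
\[
 \iota_\theta=R_\theta+(1-\theta)(\id-R_0)+\theta(\pi_*\circ R_1-R_1).
\]
This family is analytic and $C^1$-close to the smooth isotopy, so it has the required
properties.

Let $\Phi$ be the harmonic function in $\FF_\theta$ which tends to zero at infinity
and has the same normal derivative as the normal component of
$\partial_\theta\iota_\theta$. In case (P) it exists because $H$ has mean zero. We
claim that $\Phi$ is analytic in $(\theta,x)$ near the boundary, up to the boundary.
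Fix $\theta_*$. Let $\pi$ be the nearest-point projection onto $\partial\FF_{\theta_*}$,
and let $\chi$ be a cutoff function equal to $1$ near this surface. For $\theta$ near
$\theta_*$, the map
\[
 \Xi_\theta=\id+\chi\,(\iota_\theta\circ\iota_{\theta_*}^{-1}-\id)\circ\pi
\]
is a diffeomorphism from $\FF_{\theta_*}$ onto $\FF_\theta$. The function
$\Phi_*=\Phi\circ\Xi_\theta$ solves $\dv(M_\theta\nabla\Phi_*)=0$ with conormal data
$g_\theta$. Here $M_{\theta_*}=I$, and $M_\theta=I$ outside a bounded set. Both
$M_\theta$ and $g_\theta$ extend holomorphically in $\theta$, and they are jointly
analytic near the boundary. In case (P), $g_\theta$ has mean zero also for complex
$\theta$. By the Lax-Milgram lemma in the homogeneous space $\dot H^1$ and by elliptic
regularity, $\Phi_*$ is holomorphic in $\theta$ and smooth up to the boundary. As a
function of $(x,\re\theta,\im\theta)$, it therefore satisfies
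\[
 (\partial_{\re\theta}^2+\partial_{\im\theta}^2)\Phi_*+\dv(M_\theta\nabla\Phi_*)=0
\]
with the same conormal condition. Near $\theta_*$ this is a small perturbation of the
Neumann problem for the Laplacian. A smooth solution of an elliptic boundary value
problem satisfying the complementing condition, with analytic coefficients, data, and
boundary, is analytic up to the boundary \cite[Sections~6.6--6.7]{M}. This proves the
claim. Outside a bounded set, $\Phi=\Phi_*$ is harmonic in $x$ and holomorphic in
$\theta$, and hence jointly analytic.

The vector $\nabla\Phi\circ\iota_\theta-\partial_\theta\iota_\theta$ is tangent to
$\iota_\theta(S)$. It thus equals $d\iota_\theta(Y_\theta)$ for an analytic
time-dependent vector field $Y_\theta$ on $S$. If $\omega_\theta$ is the flow of
$Y_\theta$, then $X=\iota_\theta\circ\omega_\theta$ is analytic and satisfies
$X_\theta=\nabla\Phi\circ X$.
\end{proof}

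\section{Formation of a cusp}\label{sec4}

In this section, $S$ is the unit sphere in case (E).

\begin{Proposition}\label{P02}
In both cases there exist $\theta_0>0$ and a potential motion on $[-\theta_0,0]$ with
the following properties.
\begin{enumerate}
\item[(i)] The map $X(0,\cdot)$ is injective. It is an immersion outside one closed
curve, across which it has the profile in Definition~\ref{D01}\,(d).
\item[(ii)] The norms of $\Phi$, $\Phi_\theta$, $\nabla\Phi$ in $L^\infty(\FF_\theta)$
and the norm of $\nabla\Phi$ in $H^1(\FF_\theta)$ are bounded for $\theta<0$.
\item[(iii)] $C^{-1}|\theta|^{-1}\le\|\nabla^2\Phi\|_{L^\infty(\FF_\theta)}\le C|\theta|^{-1}$.
\end{enumerate}
In case (P), the graph $X(-\theta_0,S)$ has mean height zero.
\end{Proposition}

\begin{proof}
\emph{Step 1. A family of branched potentials.}
We use a complex coordinate $z$ in a plane, and write planar vectors as complex
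numbers. In case (P), $z=x_1+ix_3$. In case (E) the motion is axisymmetric, and
$z=x_3+ir$, where $r$ is the signed distance to the $x_3$-axis. For
$\zeta=\alpha+i\beta$ with $\beta>0$, and for a parameter $b$ near $1$, we set
$z=Z(\zeta,b)$ and define a potential $\Phi^b$ as follows.

In case (P), let $\ell=2\pi$ and
\[
 Z=\zeta+ie^{i\zeta}+ib,\qquad \Phi^b=\re\bigl(e^{i\zeta}-\tfrac12e^{2i\zeta}\bigr).
\]
The derivative $Z_\zeta=1-e^{i\zeta}$ has positive real part in the closed upper
half-plane, except at the points of $\ell\ZZ$. Hence $Z$ is injective there. The
function $\Phi^b$ is harmonic in $z$, and
$(\partial_1-i\partial_3)\Phi^b=ie^{i\zeta}$.

In case (E), let $\ell=\pi$ and $Z=ib\cos\zeta$. Thus $x_3=b\sin\alpha\sinh\beta$ and
$r=b\cos\alpha\cosh\beta$ are oblate spheroidal coordinates. The map $Z$ sends the
upper half-plane, modulo $2\pi$, bijectively onto the complement of $[-ib,ib]$. Put
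\[
 \Phi^b=\frac b2\int_{\sinh\beta}^\infty
 \Bigl(1-\frac{r^2}{b^2(1+\tau^2)}-\frac{x_3^2}{b^2\tau^2}\Bigr)\frac{d\tau}{1+\tau^2}.
\]
Up to a constant factor, this is the exterior Newtonian potential of a homogeneous
spheroid with focal circle $\{|r|=b,\ x_3=0\}$. It is harmonic in $\RR^3$ outside the
focal disc and tends to zero at infinity \cite[Chapter~VII]{K}. The integrand vanishes
at the lower limit, so the gradient is obtained by differentiating under the integral
sign. With $\Lambda(\beta)=\frac\pi2-\arctan(\sinh\beta)$, we find
$\Phi^b=\frac12(b\Lambda+x\cdot\nabla\Phi^b)$, as well as the formula below.

In both cases, the gradient has the form
\begin{equation}\label{U}
 \nabla\Phi^b=U(\alpha,\beta):=-U_1(\beta)\sin\alpha-iU_2(\beta)\cos\alpha ,
\end{equation}
where
\[
 U_1=U_2=e^{-\beta}\ \text{ in case (P)},\qquad
 U_1=1-\Lambda\sinh\beta,\quad U_2=\tfrac12(\Lambda\cosh\beta-\tanh\beta)
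 \ \text{ in case (E)}.
\]
We shall use the following common properties. The functions $U_1$, $U_2$ are
real-analytic on all of $\RR$, and $U_1(0)=1$. The potential $\Phi^b$ is an analytic
function of $(\alpha,\beta,b)$, also across $\beta=0$. The zeros of $Z_\zeta$ are the
points of $\ell\ZZ$, and
\begin{equation}\label{Z}
 Z_b(0,b)=i,\qquad Z_\zeta(\zeta,1)=-i\zeta+O(\zeta^2).
\end{equation}

\emph{Step 2. The equation for the interface.}
We look for a curve $z(\theta,s)=Z(\zeta(\theta,s),b(\theta))$ which moves with the
velocity \eqref{U}. This means that
\begin{equation}\label{kin}
 Z_\zeta\,\zeta_\theta+Z_b\,b'=U .
\end{equation}
At $\theta=0$ we prescribe $b=1$ and
\[
 \zeta(0,s)=\gamma(s):=s+i\kappa\sin^2(\pi s/\ell),
\]
with a fixed $\kappa>0$. The coefficient of $\zeta_\theta$ in \eqref{kin} then
vanishes at $s=0$. We use the free function $b$ to remove the resulting pole.

Let $\mathcal X$ be the Banach space of bounded holomorphic $\ell$-periodic functions
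on the strip $|\im s|<\delta$. Choose $\delta$ so small that the only zeros of
$Z_\zeta(\gamma(s),1)$ in the closed strip are the simple zeros at $\ell\ZZ$. Consider
$\zeta\in\gamma+\mathcal X$ close to $\gamma$, and $b\in\mathbb C$ close to $1$. By
Rouch\'e's theorem, $Z_\zeta(\zeta(s),b)$ has exactly one zero $s_0$ in the disc
$|s|<\delta/2$. This zero is simple, satisfies $\zeta(s_0)=0$, and depends
holomorphically on $\zeta$. Outside this disc and its translates by $\ell\ZZ$, the
function $|Z_\zeta(\zeta(s),b)|$ is bounded from below. Define
\[
 \alpha(s)=\frac{\zeta(s)-\zeta(-s)}{2},\qquad
 \beta(s)=\frac{\zeta(s)+\zeta(-s)}{2i},\qquad
 \mathcal U(s)=U(\alpha(s),\beta(s)),
\]
which makes sense if $\delta$ is small, and set
\begin{equation}\label{field}
 B(\zeta)=-i\,\mathcal U(s_0),\qquad
 F(\zeta,b)(s)=\frac{\mathcal U(s)-B(\zeta)Z_b(\zeta(s),b)}{Z_\zeta(\zeta(s),b)} .
\end{equation}
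By \eqref{Z}, the numerator vanishes at $s_0$. Under $s\mapsto s+\ell$, the numerator
and the denominator are both unchanged in case (P), and both change sign in case (E).
Hence $F(\zeta,b)\in\mathcal X$. By the maximum principle, the norm of an element of
$\mathcal X$ is its supremum outside the discs. There the denominator in \eqref{field}
is bounded from below. It follows that $(F,B)$ is a holomorphic map from a
neighborhood of $(\gamma,1)$ into $\mathcal X\times\mathbb C$. In particular, there is
no loss in the width of the strip. The problem
\[
 \zeta_\theta=F(\zeta,b),\qquad b'=B(\zeta),\qquad (\zeta,b)|_{\theta=0}=(\gamma,1)
\]
thus has a unique solution, holomorphic for complex $\theta$ near $0$.

Next, consider the closed real affine subspace on which $b$ is real and
\begin{equation}\label{sym}
 \zeta(-\bar s)=-\overline{\zeta(s)} .
\end{equation}
It contains $(\gamma,1)$. On this subspace, $\alpha$ and $\beta$ coincide with
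$\re\zeta$ and $\im\zeta$ for real $s$, and they are odd and even respectively. The
point $s_0$ is purely imaginary, because $-\bar s_0$ is also a zero. Hence
$\alpha(s_0)$ is imaginary and $\beta(s_0)$ is real, so that $B$ is real by \eqref{U}.
The functions $\mathcal U(s)$ and $Z_b(\zeta(s),b)$ satisfy \eqref{sym}, while
$Z_\zeta(\zeta(s),b)$ satisfies it with the opposite sign. Therefore $F$ satisfies
\eqref{sym}, and the subspace is invariant for real $\theta$. We have obtained a
solution of \eqref{kin}, analytic in $(\theta,s)$ for real $s$ and small real $\theta$
of either sign.

\emph{Step 3. The geometry.}
We have $z_s(0,0)=0$. Differentiating $z_\theta=U$ in $s$ gives
\begin{equation}\label{zst}
 z_{s\theta}(0,0)=-U_1(0)=-1 .
\end{equation}
On the other hand, $z_s=Z_\zeta\zeta_s$ and $Z_\zeta(0,b)=0$ for all $b$, so \eqref{Z}
gives $z_{s\theta}(0,0)=-i\zeta_\theta(0,0)$. Consequently
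$\beta_\theta(0,0)=-1$. Since $\beta(0,s)=\kappa\sin^2(\pi s/\ell)$, we get, for small
$\theta_0$,
\begin{equation}\label{beta}
 \beta(\theta,s)\ge c\bigl(|\theta|+\dist(s,\ell\ZZ)^2\bigr),\qquad
 \alpha_s(\theta,s)\ge\tfrac12,\qquad -\theta_0\le\theta\le0 .
\end{equation}
For $\theta<0$, the curve $\zeta(\theta,\cdot)$ is thus a graph in the open upper
half-plane. By Step~1, $z(\theta,\cdot)$ is an embedded curve, and $Z$ maps the region
$D_\theta$ above the graph onto the region outside, or above, this curve. At
$\theta=0$ the graph meets the real axis only at $\ell\ZZ$. Hence $z(0,\cdot)$ is
still injective (modulo $2\pi$ in case (E)), and $z_s(0,s)\ne0$ for
$s\notin\ell\ZZ$. A Taylor expansion gives
\begin{equation}\label{profile}
 z(0,s)=z(0,0)-\tfrac i2s^2+c_0s^3+O(s^4),
\end{equation}
with $c_0=\kappa/4+1/6$ in case (P) and $c_0=\kappa$ in case (E).

In case (E), let $X$ map the point of $S$ with latitude $s$ to the point with the same
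longitude and with meridian coordinate $z(\theta,s)$. By \eqref{sym} and periodicity,
$\zeta(\theta,\pi-s)=\pi-\overline{\zeta(\theta,s)}$. Thus $r$ is odd about
$s=\pm\pi/2$, while $x_3$ and the trace of the potential are even. Therefore
$r/\cos s$, $x_3$, and this trace are analytic functions of $(\theta,\sin s)$, and so
they are analytic at the poles. The singular curve is the equator.

In case (P), let $X$ be given by $z(\theta,y_1)$ and $X_2=y_2$. The function
$\re z_s(0,\cdot)$ is even and periodic, vanishes at $0$, and converges in $C^2$ to
$1-\cos s$ as $\kappa\to0$. We fix $\kappa$ so that
\begin{equation}\label{graph}
 \tfrac12(1-\cos s)\le\re z_s(0,s)\le\tfrac98(1-\cos s).
\end{equation}
By \eqref{zst}, after decreasing $\theta_0$, we have $\re z_s>0$ for
$-\theta_0\le\theta<0$, so the interfaces are graphs. A vertical translation of the
whole motion makes the mean height zero at $\theta=-\theta_0$.

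With $\Phi(\theta,\cdot)=\Phi^{b(\theta)}$, the pair $(X,\Phi)$ is a potential motion,
and (i) holds.

\emph{Step 4. The estimates.}
By \eqref{decay}, it suffices to consider a bounded range of $\beta$. There $\Phi$ and
$\nabla\Phi$ are bounded. The derivative of $\Phi^b$ in $b$, at fixed $x$, equals
$-\partial_3\Phi$ in case (P) and $(\Phi-x\cdot\nabla\Phi)/b$ in case (E). Thus
$\Phi_\theta$ is bounded. By \eqref{U},
\[
 |\nabla^2\Phi|\le C|Z_\zeta|^{-1}\le C\dist(\zeta,\ell\ZZ)^{-1}.
\]
In case (E) we have used that the azimuthal entry
$r^{-1}\partial_r\Phi=-U_2/(b\cosh\beta)$ of the Hessian is bounded. The area element
is $|Z_\zeta|^2\,d\alpha\,d\beta$, so $\nabla^2\Phi$ is bounded in $L^2$. This proves
(ii). In $D_\theta$ we have $\beta\ge c|\theta|$ by \eqref{beta}, which gives the upper
bound in (iii). Finally, $z_{s\theta}=(\nabla^2\Phi)z_s$ on the interface. At $s=0$ we
have $|z_s|\le C|\theta|$ and $|z_{s\theta}|\ge1/2$ by \eqref{zst}, and the lower bound
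follows.
\end{proof}

\section{The elastic equation with Cauchy data on the interface}\label{sec5}

Near $\Gc$ we write the points of $\overline{\Oe}$ as $y'-\tau N(y')$, with $y'\in\Gc$
and $\tau\ge0$. The wave speeds are $c_1\ge c_2$, where $\rho c_1^2=\mu+\mu'+\lambda$
and $\rho c_2^2=\mu$. Let $\mathcal O$ be a neighborhood of $\Gc$ in its
complexification. We denote by $\mathcal A(\mathcal O)$ the space of smooth maps, with
bounded derivatives of all orders, from $t\in\RR$ into the bounded holomorphic
functions on $\mathcal O$ which are real on $\Gc$.

\begin{Lemma}\label{L03}
There exists $d>0$, depending only on $\Gc$, $\mathcal O$, and the elastic constants,
with the following property. For all $\psi,h\in\mathcal A(\mathcal O)$, there is a
smooth solution of $\mathcal Lw=0$ in $\{t\in\RR,\ 0\le\tau\le d\}$ such that
\begin{equation}\label{Cauchy}
 w=\psi,\qquad \Sigma(w)N=h\qquad\text{on }\Gc .
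\end{equation}
It depends linearly on the data, and its value at time $t$ and depth $\tau$ depends
only on the data at the times $t'$ with $|t'-t|\le\tau/c_2$. If $\psi$ and $h$ are odd
in $t$, so is $w$.
\end{Lemma}

\begin{proof}
Let $\Pi_1=N\otimes N$, $\Pi_2=I-\Pi_1$, and $Q=\rho(c_1^2\Pi_1+c_2^2\Pi_2)$. These
matrices depend analytically on $y'$ and do not depend on $\tau$. The equation reads
\begin{equation}\label{side}
 Qw_{\tau\tau}-\rho w_{tt}=A_1w_\tau+A_2w,
\end{equation}
where $A_j$ is a differential operator of order $j$ in $y'$ with coefficients analytic
in $(\tau,y')$. On $\Gc$, the traction $\Sigma(w)N$ is the sum of $-Qw_\tau$ and a
first-order tangential expression in $w$. Thus \eqref{Cauchy} prescribes $w$ and
$w_\tau$ at $\tau=0$, in the class $\mathcal A$ of a slightly smaller neighborhood.

For fixed $y'$, the left side of \eqref{side} acts on $\Pi_1w$ and $\Pi_2w$ as
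one-dimensional wave operators in $(\tau,t)$. Let $w^0$ be the solution, given by
d'Alembert's formula, with the prescribed Cauchy data and zero right side. The
solution with zero Cauchy data and right side $R$ is
\[
 \mathcal KR(t,\tau)=\sum_{j=1}^2\frac1{2\rho c_j}\int_0^\tau
 \int_{|t'-t|\le(\tau-\tau')/c_j}\Pi_jR(t',\tau')\,dt'\,d\tau' .
\]
Therefore $w=w^0+\mathcal KR$ solves \eqref{side} if
\begin{equation}\label{series}
 R=\sum_{n\ge0}(A_1\partial_\tau\mathcal K+A_2\mathcal K)^nR^0,\qquad
 R^0=A_1w^0_\tau+A_2w^0 .
\end{equation}

The terms of the series are globally defined and local in $y'$, so we may estimate
them in finitely many analytic charts. Choose $\delta\in(0,1]$ such that $R^0$ and all
the coefficients are bounded and holomorphic in the complex polydiscs of radius
$2\delta$ about the points of $\Gc$, for $\tau\le\delta$. Let $\|\cdot\|$ denote the
supremum over $t\in\RR$ and over any concentric smaller polydisc. Then
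\[
 \|\partial_\tau\mathcal KR(\tau)\|\le C\int_0^\tau\|R(\tau')\|\,d\tau',\qquad
 \|\mathcal KR(\tau)\|\le C\int_0^\tau(\tau-\tau')\|R(\tau')\|\,d\tau' .
\]
The $n$-th term of \eqref{series} is a sum of $2^n$ products. Consider one in which
the orders of the operators $A_j$ add up to $m\in[n,2n]$. It contains $m$ integrations
in $\tau$. Apply the Cauchy estimate to each $A_j$, decreasing the radius by
$\delta/n$ each time. On the polydisc of radius $\delta$, the product is bounded by
\[
 C^n\Bigl(\frac n\delta\Bigr)^m\frac{\tau^m}{m!}\sup_\tau\|R^0\|
 \le C^n\Bigl(\frac{e\tau}\delta\Bigr)^m\sup_\tau\|R^0\| .
\]
Hence the series converges for $\tau\le d$ if $d/\delta$ is small, regardless of the
size of the data. All the operators commute with $\partial_t$, so the same holds for
every time derivative. Smoothness in $\tau$ then follows from \eqref{side}. The
remaining assertions are clear from the formulas.
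\end{proof}

\begin{Lemma}\label{L04}
Let $d$ be a width for which the conclusion of Lemma~\ref{L03} holds, and let
$0<T<d/(2c_1)$. If $\psi,h\in\mathcal A(\mathcal O)$ vanish for $t\le T/4$, then there
is a solution $w\in C^\infty([0,T]\times\overline{\Oe})$ of \eqref{EL} and
\eqref{Cauchy} with $w(0)=0$ and $w_t(0)\in C_c^\infty(\Oe)$.
\end{Lemma}

\begin{proof}
Replace the data by their odd extensions from $t\ge0$, and let $w^\sharp$ be the
solution given by Lemma~\ref{L03}. Then $w^\sharp(0)=0$ by oddness, and
$w^\sharp_t(0)=0$ for $\tau<c_2T/4$. Let $\chi(\tau)$ be equal to $1$ for
$\tau\le d/2$ and supported in $\tau<d$. The function $\mathcal L(\chi w^\sharp)$ is
smooth and supported in $d/2\le\tau<d$, and we extend it by zero outside $\Oe$. Let
$w^\flat$ solve $\mathcal Lw^\flat=-\mathcal L(\chi w^\sharp)$ in $\RR^3$, or in
$\TT^2\times\RR$, with zero initial data. The speed of propagation is at most $c_1$,
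so $w^\flat$ vanishes near $\Gc$ for $0\le t\le T$. Take $w=\chi w^\sharp+w^\flat$.
\end{proof}

When $\Oe$ is a union of slabs, both constructions preserve two-dimensionality.

\section{Singular solutions to the fluid-structure system}\label{sec6}

\subsection{Solutions starting from rest}

In either model geometry, let $(X^2,\Phi^2)$ be the motion of Proposition~\ref{P02}.
Let $(X^1,\Phi^1)$ be the motion of Lemma~\ref{L02} which carries $S$ onto the image
of $X^2(-\theta_0,\cdot)$. Composing $X^2$ with a fixed analytic diffeomorphism, we may
assume that $X^2(-\theta_0,\cdot)=X^1(1,\cdot)$. Choose $\theta_1>0$ such that $X^2$
and $\Phi^2\circ X^2$ are analytic for $\theta\in[-\theta_0,\theta_1]$.

Fix smooth functions $\Theta_1\colon[0,\frac12]\to[0,1]$ and
$\Theta_2\colon[\frac12,\infty)\to[-\theta_0,\theta_1]$ as follows. The first equals
$0$ on $[0,\frac14]$ and $1$ near $\frac12$. The second equals $-\theta_0$ near
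$\frac12$, is negative on $[\frac12,1)$, is eventually constant, and satisfies
$\Theta_2(1)=0$ and $\Theta_2'(1)>0$. Given $T>0$, apply Lemma~\ref{L01} with $p_0=0$
and $\vartheta(t)=\Theta_j(t/T)$, using the first motion on $[0,T/2]$ and the second on
$[T/2,T)$. The fluid is at rest near $t=T/2$. We thus obtain a smooth Navier-Stokes
flow on $[0,T)$, which is at rest for $t\le T/4$, and whose flow map is a
diffeomorphism up to the boundary for $t<T$. Since $-\vartheta(t)$ is comparable to
$T-t$ near $T$, Proposition~\ref{P02} gives the properties (b)--(d) of
Definition~\ref{D01}.

On $S$, set $\psi=\eta-\id$ and let $h$ be the right side of \eqref{traction}. These
formulas make sense for all $t\ge0$, and we extend them by zero to $t<0$. They are
finite sums of terms $g(t)G(\vartheta(t),y)$, where $g$ is smooth and the analytic
functions $G$ do not depend on $T$. Therefore
\begin{equation}\label{key}
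 \psi,h\in\mathcal A(\mathcal O),\qquad\text{with $\mathcal O$ independent of $T$}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T01}]
Use case (E) with $S=\Gc$. Take $d$ from Lemma~\ref{L03} and $T_0=d/(4c_1)$. For
$T\le T_0$, Lemma~\ref{L04} provides the displacement $w$. The conditions \eqref{BC}
hold by \eqref{traction} and \eqref{Cauchy}. By \eqref{decay}, we have
$u=O(|x|^{-2})$ and $p=O(|x|^{-1})$, with the corresponding decay of derivatives.
Hence the solution is strong on $[0,T']$ for every $T'<T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T02}]
(i) Use case (P), dilated by the factor $1/n$, with $n\in\mathbb N$, and translated to
the face $y_3=L_2$. That is, replace each motion by
\begin{equation}\label{dil}
 L_2e_3+n^{-1}X\bigl(\theta,n(y-L_2e_3)\bigr),\qquad
 n^{-2}\Phi\bigl(\theta,n(x-L_2e_3)\bigr).
\end{equation}
The moving interface stays within $C/n$ of the plane $x_3=L_2$. Transport the face
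$y_3=L_3$ by the same flow. By \eqref{decay}, it moves by an amount exponentially
small in $n$. Fix $n$ so large that the images of the four faces remain disjoint and
the face $y_3=L_3$ stays in the region where $\Phi$ is jointly analytic. In each of the
two stages, its position and the trace of $\Phi$ on it are then analytic in
$(\theta,y)$, up to and including $\theta=0$ in the second stage. After decreasing
$\theta_1$, we see that \eqref{key} holds on this face as well.

In the middle fluid layer, take the restriction of the flow to the region between the
two moving faces. In the two outer layers take $u=0$ and $p=0$, and on the faces
$y_3=L_1$ and $y_3=L_4$ take $\psi=h=0$. For small $T$, Lemma~\ref{L04} provides the
displacement in both slabs.

(ii) Use case (E) for the unit sphere, dilated by the factor $1/n$. By \eqref{decay},
the flow moves the sphere $|y|=1$ by $O(n^{-3})$. Take the fluid outside $|y|=2$ to be
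at rest with zero pressure, and argue as in (i).

(iii) We may assume that $\varepsilon<(L-L_2)/2$. Use \eqref{dil} on the upper face,
and leave the lower fluid layer at rest with zero pressure. The equation \eqref{EL} is
invariant under the dilation $(t,y)\mapsto(nt,ny)$. After this dilation, the Cauchy
data satisfy \eqref{key} with $\mathcal O$ independent of $n$. Hence the conclusion of
Lemma~\ref{L03} holds with $d=d_0/n$, where $d_0$ does not depend on $n$, and
Lemma~\ref{L04} applies with $T=d_0/(4c_1n)$.

It remains to satisfy \eqref{wall} on the top wall. For $x_3\ge(L+L_2)/2$ and large
$n$, the potential is a series of decaying harmonic Fourier modes. Thus
$u=\nabla^\perp\Psi$ there, with a periodic stream function $\Psi$ which tends to zero
as $x_3\to\infty$. By \eqref{decay} and the choice of $T$, every space-time derivative
of $\Psi$ and $p$ is bounded in this region by $Cn^Ce^{-n(L-L_2)/2}$, with $C$
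depending on the order, up to the time $T$. Let $\chi(x_3)$ be equal to $1$ for
$x_3\le L-\varepsilon$ and to $0$ near $L$. Replace $(u,p)$ in this region by
$(\nabla^\perp(\chi\Psi),\chi p)$, and define $f$ by \eqref{NS}. Then $f$ is smooth on
$[0,T]\times\overline\Omega$ and has the stated support, and $\|f\|_{C^k}\le\varepsilon$
for large $n$.
\end{proof}

\subsection{A solution without interpenetration}

\begin{proof}[Proof of Theorem~\ref{T03}]
We place the singular time at $t=0$ and translate the time at the end. We use only the
motion of Proposition~\ref{P02} in case (P), labeled by $y_1=s-\frac12\sin s$ and then
dilated as in \eqref{dil}, with $n$ large and fixed. The face $y_3=L_3$ is transported
by the flow and is in its reference position at $t=0$. In Lemma~\ref{L01} take
\[
 \vartheta(t)=\varepsilon\Theta(t),\qquad p_0=\mu'+\delta\mu,
\]
where $\Theta\in C_c^\infty(\RR)$ equals $t$ near $0$. The constants
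$\delta\in(0,1/6]$ and $\varepsilon>0$ are chosen below, in this order. By
\eqref{traction}, at $t=0$ we have $h=-p_0\nn+O(\varepsilon)$ in $C^2$ on both faces.
Let $w^\sharp$ be the solution given by Lemma~\ref{L03} in collars of these two faces,
and write $\eta=\id+w^\sharp$ and
$J=\partial_1\eta_1\,\partial_3\eta_3-\partial_3\eta_1\,\partial_1\eta_3$.

\emph{Step 1. Positivity near the faces.}
Put $M=\mu+\mu'+\lambda$. On $y_3=L_2$ we have
$\nn=(-\partial_1\eta_3,0,\partial_1\eta_1)$, and the traction condition at $t=0$
becomes
\begin{equation}\label{normal}
 \partial_3\eta_1=\delta\,\partial_1\eta_3+O(\varepsilon),\qquad
 M\partial_3\eta_3=M+\lambda-(p_0+\lambda)\partial_1\eta_1+O(\varepsilon).
\end{equation}
By \eqref{graph} and the choice of the label,
\[
 c\sin^2(s/2)\le\partial_1\eta_1\le\tfrac32,\qquad
 |\partial_1\eta_3|\le C|\sin(s/2)| .
\]
Since $M+\lambda-\frac32(p_0+\lambda)\ge\mu(\frac12-\frac32\delta)\ge\mu/4$, we get
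$\partial_3\eta_3\ge\mu/(4M)+O(\varepsilon)$. Fix $\delta$ so small that
$J\ge c\sin^2(s/2)$ when $\varepsilon=0$. For every $\varepsilon$, the function $J$ is
even in $s$ and vanishes at $s=0$. The errors are small in $C^2$, so the same lower
bound, with a smaller $c$, holds for small $\varepsilon$.

At a cusp point, that is, for $t=0$, $y_3=L_2$, and $s\in2\pi\ZZ$, we have
$\partial_1\eta=0$. Also $\partial_3\eta_1=0$, as this function is odd in $s$. By
\eqref{normal}, \eqref{profile}, and \eqref{zst},
\[
 \partial_3\partial_1\eta_1=\delta\,\partial_1^2\eta_3+O(\varepsilon)<0,\qquad
 \partial_t\partial_1\eta_1=-2\varepsilon<0
\]
for small $\varepsilon$. For $D=\partial_3$ and $D=\partial_t$ it follows that
$DJ=(D\partial_1\eta_1)\partial_3\eta_3<0$ at this point. Thus both
$\partial_1\eta_1$ and $J$ increase when we move from a cusp point into the solid or
backward in time. Consequently,
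\begin{equation}\label{pos}
 \partial_1\eta_1>0\quad\text{and}\quad J>0
\end{equation}
in a thin collar of $y_3=L_2$ for all small $t\le0$, except at the cusp points. On
$y_3=L_3$, at $t=0$, we have $\partial_1\eta=e_1$ and
$\partial_3\eta_3=1-p_0/M+O(\varepsilon)>0$. Hence \eqref{pos} holds near that face
too. We now fix $\varepsilon$.

\emph{Step 2. Extension to the slabs.}
Where $\partial_1\eta_1>0$ on a whole horizontal circle, we may write
$\eta_3=G(\eta_1,y_3)$, and then $J=\partial_1\eta_1\,\partial_3G$. If \eqref{pos}
holds in a closed slab, this representation shows that $\eta$ is an
orientation-preserving diffeomorphism onto the region between the images of the two
faces.

Consider the lower slab at $t=0$. In the collar, for $y_3<L_2$, we have
$\partial_3G>0$, and $G$ is close to $L_2$ and so larger than $L_1$. Keeping $G$
unchanged in a thinner collar, extend it to a smooth function $\tilde G$ for
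$L_1\le y_3<L_2$, with $\partial_3\tilde G>0$ and $\tilde G=y_3$ near $L_1$. Let
$0\le\chi(y_3)\le1$ be supported in the collar and equal to $1$ near $L_2$, and put
\[
 \tilde\eta_1=\chi\eta_1+(1-\chi)y_1,\qquad \tilde\eta_2=y_2,\qquad
 \tilde\eta_3=\tilde G(\tilde\eta_1,y_3).
\]
This map equals $\eta(0,\cdot)$ near $y_3=L_2$ and the identity near $y_3=L_1$. It
satisfies \eqref{pos} except at the cusp points. Treat the upper slab in the same way,
and let $\tilde w=\tilde\eta-\id$.

Let $\chi_0(y_3)$ be equal to $1$ near the two inner faces and supported where
$\tilde w=w^\sharp(0)$. The function $\hat w=\tilde w+\chi_0(w^\sharp-w^\sharp(0))$
equals $w^\sharp$ near the inner faces and $0$ near the outer ones. Hence
$\mathcal L\hat w$ vanishes near $\Gc$. As in Lemma~\ref{L04}, add the solution of
$\mathcal Lw^\flat=-\mathcal L\hat w$ with zero data at $t=0$. For small $T$, the sum
$w=\hat w+w^\flat$ solves \eqref{EL} on $[-T,0]$, coincides with $\hat w$ near $\Gc$,
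and equals $\tilde w$ at $t=0$. After decreasing $T$, the map $\id+w$ satisfies
\eqref{pos} in both closed slabs for $-T\le t<0$. This follows from Step~1 near the
inner faces, and by compactness elsewhere.

As before, the two outer fluid layers are at rest with zero pressure, and the middle
layer carries the potential flow. At $t=-T$, let $\eta_0$ be the identity on the outer
layers. On the middle layer, let it be any two-dimensional diffeomorphism onto the
region between the two graphs with the prescribed boundary values. A translation of
the time by $T$ completes the proof.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Proposition~\ref{P01}]
Let $(v,q,w)$ be one of the solutions constructed above, and let
$(\tilde v,\tilde q,\tilde w)$ be a strong solution on $[0,T']$, $T'<T$, with the same
data. We extend $f$ by zero outside $\Omega$. Set
\[
 V=\tilde v-v,\qquad W=\tilde w-w,\qquad E=\tilde\eta-\eta=\int_0^tV,\qquad
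 A=\tilde a-a ,
\]
and write $\|\cdot\|$ for $L^2$ norms. The matrices $\nabla\eta$ and
$\nabla\tilde\eta$ are bounded and have determinant $J_0$. Moreover,
$\nabla^2\tilde\eta\in L^\infty_tL^3_y$, and $m=1+\|\nabla\tilde v\|_{L^\infty}$ belongs
to $L^2(0,T')$. The function $q$ is bounded, and
$\nabla v,\nabla v_t\in L^\infty_t(L^3_y\cap L^\infty_y)$. Since the cofactor matrix is
quadratic, $|A|\lesssim|\nabla E|$ and $|A_t|\lesssim|\nabla V|+|\nabla E|$.

We have $\tilde a:\nabla V=g$, where $g=-A:\nabla v$. Let
$\mathcal B\colon(L^2\cap L^{6/5})(\Of)\to H^1(\Of)$ be a bounded right inverse of the
divergence whose values vanish on $\Gf$. For $\Omega=\RR^3$, apply $\nabla\Delta^{-1}$
to the extension by zero. Otherwise, extend by a constant in $\Oe$ to a function with
mean zero, and apply the Bogovski\u\i{} operator of $\Omega$. Define
\[
 \varphi=J_0^{-1}(\nabla\tilde\eta)\,\mathcal Bg\quad\text{in }\Of,
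\]
and extend $\varphi$ to $\Oe$ by a fixed operator which is bounded in $L^2$ and $H^1$.
By the Piola identity, $\tilde a:\nabla\varphi=\dv(\tilde a^T\varphi)=g$. The bounds
above give
\begin{equation}\label{corr}
 \|\varphi\|_{H^1}\lesssim\|\nabla E\|,\qquad
 \|\varphi_t\|\lesssim\|\nabla V\|+m\|\nabla E\| .
\end{equation}

Test the difference of the two systems with the function $\xi\in H^1(\Omega)$ which
equals $V-\varphi$ in $\Of$ and $W_t-\varphi$ in $\Oe$. The integrals over $\Gc$ cancel
by \eqref{BC}. Since $\tilde a:\nabla\xi=0$ in $\Of$, the pressure $\tilde q$ drops
out, and the remaining pressure term has absolute value
$|\int qA:\nabla\xi|\lesssim\|\nabla E\|\,\|\nabla\xi\|$. When $\Omega=\RR^3$, this is
justified by cutting off $\xi$ at the radius $R$. The error is at most
$C(\|q\|_{L^6(|y|>R)}+\|\tilde q\|_{L^6(|y|>R)})\|\xi\|$, which tends to zero. The
difference of the viscous stresses is $(\mathbb D_\eta V)a+O(m|\nabla E|)$, and Korn's
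inequality in $\Of(t)$ gives
\[
 \int_{\Of}(\mathbb D_\eta V)a:\nabla V\ge c\|\nabla V\|^2-C\|V\|^2
\]
uniformly on $[0,T']$. The force contributes at most $C\|E\|\,\|\xi\|$. In the terms
containing $V_t\cdot\varphi$ and $W_{tt}\cdot\varphi$ we integrate by parts in time.
Put
\[
 \mathcal E=\|V\|^2+\|E\|^2+\|W_t\|^2+\|W\|_{H^1}^2,\qquad
 \mathcal D(t)=\int_0^t\|\nabla V\|^2 .
\]
Using \eqref{corr}, Korn's inequality in $\Oe$, and Young's inequality, we arrive at
\[
 \mathcal E(t)+\mathcal D(t)\le C\|\nabla E(t)\|^2
 +C\int_0^t\bigl(\mathcal E+m^2\|\nabla E\|^2\bigr).
\]
Now $\|\nabla E(t)\|^2\le t\mathcal D(t)$. For $t\le1/(2C)$ the first term on the right
is absorbed, and Gronwall's lemma gives $V=0$ and $W=0$. The constants are uniform on
$[0,T']$, so finitely many repetitions cover this interval. The equations and
\eqref{BC} then give $\tilde q=q$.

A strong solution on $[0,T]$ would therefore agree with ours on $[0,T)$. It would
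satisfy $\nabla u\circ\eta=J_0^{-1}(\nabla v)a^T\in L^2(0,T;L^\infty)$, which
contradicts Definition~\ref{D01}\,(c).
\end{proof}

\end{document}
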